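\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Bipartite Edge Coloring in Linear Time\\ above Polylogarithmic Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two randomized edge coloring algorithms for simple graphs with $n$ nodes, $m$ edges and maximum degree $\Delta\ge\log^c n$, where $c$ is an absolute constant. (1) An algorithm that colors a bipartite graph with exactly $\Delta$ colors in $O(m)$ expected time. (2) An algorithm that colors a general graph with $\Delta+O(\sqrt{\Delta\log n})$ colors in $O(m)$ expected time. Result (1) is optimal both in colors and in time, and it implies that \emph{every} simple bipartite graph can be $\Delta$-edge-colored in $O(m\log\log n)$ expected time. The best earlier bound was $O(m\log\Delta)$ [Cole, Ost and Schirra, Combinatorica 2001]. For the number of colors in result (2), the best earlier bound was also $O(m\log\Delta)$ [Assadi, SODA 2025; Assadi et al., STOC 2025].
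\end{abstract}

\part{EXTENDED ABSTRACT}

\section{Introduction}

This paper studies the \emph{bipartite edge coloring} problem. The input is a bipartite graph with $n$ nodes, $m$ edges and maximum degree $\Delta$, and the task is to partition its edges into $\Delta$ matchings. K\"onig proved in 1916 that such a partition always exists~\cite{Konig}.

Fast algorithms for this problem start from Gabow's observation that an Euler tour splits a regular bipartite graph of even degree into two regular halves~\cite{Gabow}. A long line of work~\cite{GK,CH,Schrijver} led to the $O(m\log\Delta)$ time algorithm of Cole, Ost and Schirra~\cite{COS}. To our knowledge, this bound has not been improved since, even with randomization and even on simple graphs.

The logarithm appears in each of the standard approaches. Repeated halving handles every edge on $\log\Delta$ levels. The random walks of Goel, Kapralov and Khanna~\cite{GKK} spend $O(n\log n)$ time on each color. For general graphs, Assadi et al.~\cite{ABB} find a $(\Delta+1)$-edge-coloring in $O(m\log\Delta)$ time. With $(1+\epsilon)\Delta$ colors, linear time is known for constant $\epsilon$~\cite{BCPS,BD,Assadi}. However, the best dependence on $\epsilon$ is $O(m\log(1/\epsilon))$~\cite{Assadi}, which is again $O(m\log\Delta)$ when $\epsilon=\Delta^{-\Omega(1)}$. This leaves the question of whether an optimal edge coloring of a bipartite graph can be found in linear time.

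\paragraph{Our Results.} We answer the question positively for all simple graphs whose maximum degree exceeds a fixed polylogarithm.

\begin{theorem}\label{th:main}
There is a constant $c$ and a Las Vegas algorithm that computes a $\Delta$-edge-coloring of any simple bipartite graph with $\Delta\ge\log^c n$ in $O(m)$ expected time.
\end{theorem}

For smaller $\Delta$ we can run the algorithm of~\cite{COS}. Hence every simple bipartite graph can be optimally edge colored in $O(\min\{m\log\log n,\ m+n\log^{O(1)}n\})$ expected time. We do not obtain linear time for smaller degrees, or for arbitrary multigraphs. The constant $c$ is large and we have not tried to reduce it.

Our starting point is the rounding scheme that Bhattacharya, Henzinger and Nanongkai~\cite{BHN} designed for dynamic matching, building on~\cite{IS}. They pass a uniform fractional matching through a hierarchy of Euler tour splits, and they let every layer make a small error, so that the errors of all layers together stay negligible. We apply such a hierarchy to the fractional matching with weight $1/\Delta$ on each edge, and we add two ideas.

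First, only a $1/\log^2 n$ fraction of the edges has to pass through the hierarchy. Roughly, these are the edges between the clusters of an expander decomposition. The hierarchy keeps one count per cluster exact, and all remaining errors can be repaired inside the clusters. Second, the other edges can be matched by a greedy process that we call a \emph{relay}. It misses only an inverse polylogarithmic fraction of the nodes, and yet each of its probes succeeds with constant probability.

\begin{theorem}\label{th:general}
There is a constant $c'$ and a Las Vegas algorithm that edge colors any simple graph with $\Delta\ge\log^{c'}n$, using $\Delta+O(\sqrt{\Delta\log n})$ colors, in $O(m)$ expected time.
\end{theorem}

Theorem~\ref{th:general} follows from Theorem~\ref{th:main} by the random bipartition method of Karloff and Shmoys~\cite{KS}.

Several other ingredients come from earlier work. Rounding along randomly oriented cycles is used in~\cite{GKPS} and, together with matrix concentration, in~\cite{CGP}. Finishing a near-perfect matching inside a small random set is a form of absorption~\cite{RRS}. The relay is related to the cover-down step of iterative absorption~\cite{BKLO}. Our last step uses Tanner's expansion argument~\cite{Tanner} and Motwani's observation that expanders have short augmenting paths~\cite{Motwani}. Approximate degree splitting also underlies recent dynamic algorithms for $(1+\epsilon)\Delta$-edge-coloring~\cite{Chr,GP}.

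\paragraph{Organization.} Section~\ref{sec:prelim} collects the tools that we need. Section~\ref{sec:bip} describes the algorithm for Theorem~\ref{th:main} and states the guarantee of each step. Section~\ref{sec:gen} proves Theorem~\ref{th:general}, and Section~\ref{sec:open} lists open problems. Part II contains the remaining proofs.

\subsection{Notations and preliminaries}\label{sec:prelim}

Input graphs have no isolated nodes. We use a RAM with $O(\log n)$-bit words that can draw a uniform integer from a polynomial range in constant time. The two \emph{sides} of a bipartite graph are $L$ and $R$. A node-set is \emph{balanced} if it has equally many nodes on both sides. We write $a=b\pm\eta$ for $|a-b|\le\eta$. Vector norms are Euclidean, matrix norms are spectral, and $J$ is the all-ones matrix.

\begin{theorem}[\cite{COS}]\label{th:cos}
A bipartite multigraph can be $\Delta$-edge-colored in $O(m\log\Delta)$ time. A perfect matching in a regular bipartite multigraph can be found in $O(m)$ time.
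\end{theorem}

\begin{theorem}[\cite{SW}]\label{th:sw}
Given a multigraph with $m$ edges and $\phi\in(0,1)$, a randomized algorithm finds in $O(m\log^4 m/\phi)$ time, with high probability, a partition of the nodes with the following properties. Only $O(\phi m\log^3 m)$ edges join different parts. For each part $C$ and each $Q\subset C$, at least $\phi\min\{\mathrm{vol}(Q),\mathrm{vol}(C\setminus Q)\}$ edges join $Q$ to $C\setminus Q$. Here $\mathrm{vol}$ is the sum of the degrees in the input graph.
\end{theorem}

We also use Cheeger's inequality~\cite{Chung}: if a multigraph has conductance $h$, then the second largest eigenvalue of its normalized adjacency matrix is at most $1-h^2/2$. Finally, each phase of the Hopcroft--Karp algorithm takes linear time and increases the length of a shortest augmenting path~\cite{HK}.

Throughout, $\lambda$ is a sufficiently large power of two, and all graphs have at most $2^\lambda$ edges. In the end we will take $\lambda=\Theta(\log n)$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $e^{-\Omega(\lambda^2)}$. We take union bounds over $2^{O(\lambda)}$ such events without comment.

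\begin{lemma}\label{lm:scalar}
Let $X_1,\dots,X_N\in[0,\nu]$ be adapted to a filtration. Let $S=\sum_j X_j$ and $\hat S=\sum_j\Ex[X_j\mid\text{past}]$. For every fixed $\epsilon\in(0,1]$, w.o.p.\ we have $|S-\hat S|\le\epsilon\hat S+\lambda^2\nu/\epsilon$.
\end{lemma}
\begin{proof}
Let $t=\pm\epsilon$. By convexity and $e^t-1\le t+t^2$, the variable $\exp((tS-(t+t^2)\hat S)/\nu)$ is the last term of a supermartingale that starts at $1$. Apply Markov's inequality.
\end{proof}

The next lemma is a special case of the matrix Bernstein inequality.

\begin{lemma}[{\cite[Theorem 1.6]{Tropp}}]\label{lm:matrix}
Let $X_j$ be independent mean-zero random matrices with $2^{O(\lambda)}$ rows and columns. Suppose that $\|X_j\|\le\nu$, and that $\sum_j\Ex X_jX_j^\top$ and $\sum_j\Ex X_j^\top X_j$ have norm at most $\sigma^2$. Then w.o.p.\ $\|\sum_jX_j\|\le\lambda\sigma+\lambda^2\nu$.
\end{lemma}

\section{Bipartite Graphs}\label{sec:bip}

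\subsection{Setting the parameters}

All our parameters are powers of $g=\lambda^{33}$, and hence powers of two:
\[
s=g^3,\quad r=g^6,\quad q=g^{13},\quad T=g^{14},\quad \delta=T^{-2}=g^{-28},\quad \kappa=g^{-29},\quad K=g^{30},\quad \mu=g^{-110}.
\]
Most of our work goes into finding a constant fraction of the color classes of a regular graph.

\begin{theorem}\label{th:extract}
Let $G$ be a $\Delta$-regular bipartite multigraph with $m\le2^\lambda$ edges. Suppose that $\Delta$ is a power of two and that at most $\mu\Delta$ edges join any two nodes. Then we can find $\Delta/2^{13}$ edge-disjoint perfect matchings of $G$ in $O(m)$ expected time.
\end{theorem}

Deleting perfect matchings keeps a graph regular, so we can apply this theorem repeatedly at geometrically decreasing cost. Section~\ref{sec:reduction} derives Theorem~\ref{th:main} in this way. In the rest of this section, and in Sections~\ref{sec:cluster}--\ref{sec:complete}, the graph $G$ is as in Theorem~\ref{th:extract}. Note that $m=n\Delta/2$ and $n,\Delta\ge1/\mu$.

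\subsection{An overview of our approach}

\subsubsection{Clusters and hard edges}

We partition the nodes into \emph{clusters}. A cluster is \emph{nontrivial} if it has more than one node. An edge is \emph{internal} if its endpoints lie in one cluster, and \emph{external} otherwise. Let $a_{uv}$ be the number of internal edges joining $u$ and $v$. Let $d_v=\sum_u a_{uv}$, and let $e_C$ be the number of edges inside a cluster $C$.

We also choose a node-set $V^*$, called the \emph{core}. Internal edges with both endpoints in $V^*$ are \emph{soft}. All other edges are \emph{hard}, and they form the set $X$. We denote the number of soft edges at $v$ by $p_v\Delta$.

\begin{theorem}\label{th:cluster}
In $O(m)$ time, with probability $1-o(1)$, we can find clusters and a core such that:
\begin{enumerate}[label=(C\arabic*)]
\item We have $|X|\le m/\lambda^2$, and $p_v\ge1/4$ for all $v\in V^*$.
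\item In each nontrivial cluster $C$, every node has $d_v\ge\Delta/g$. Moreover, there are vectors $(\psi_v)_{v\in C}$ with $\|\psi_v\|^2\le g^{-54}$ and
\[
\frac{a_{uv}}{\sqrt{d_ud_v}}=\frac{\sqrt{d_ud_v}}{e_C}+\langle\psi_u,\psi_v\rangle\qquad\text{for all }u\in C\cap L,\ v\in C\cap R.
\]
The sum of $\psi_v\psi_v^\top$ over either side of $C$ has norm at most $1-1/g$.
\end{enumerate}
\end{theorem}

The vectors $\psi_v$ certify that $C$ is an expander. They are used only in the analysis.

\subsubsection{Splitting the hard edges}

Every node picks an independent uniform index in $\mathbb Z_q$. This partitions the two sides into \emph{classes} $L_a$ and $R_a$, for $a\in\mathbb Z_q$. We define two weight functions:
\[
x(u,v)=\frac{q\,a_{uv}}{\Delta\,p_up_v}\quad(u,v\in V^*),\qquad\qquad y(u,v)=\frac{\Delta\,a_{uv}}{d_ud_v}\quad(a_{uv}>0).
\]
Both are zero on all other pairs, and they extend to node-sets by summation. We regard the weight of a pair as shared equally by its edges. Note that $x(u,v)\le16q\mu$ and $y(u,v)\le g^2\mu$.

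By (C1), we can afford to send the hard edges through all $\log\Delta$ levels of a degree-splitting hierarchy. This decides which hard edges each color will use.

\begin{theorem}\label{th:split}
In $O(m)$ time we can compute disjoint matchings $F_1,\dots,F_\Delta\subseteq X$ for which the following holds w.o.p. Let $S_i$ be the set of nodes missed by $F_i$, and let $U_i$ be the set of nodes missed by the external edges of $F_i$.
\begin{enumerate}[label=(S\arabic*)]
\item Every node $w$ has at most $2\Delta/q$ edges to each class on the other side. If $w\in V^*$, then $(1\pm\delta/2)p_w\Delta/q$ of these edges are soft.
\item The set $S_i\cap C$ is balanced for every $i$ and every cluster $C$.
\item We have $x(w,S_i\cap V')=1\pm\delta$ for every $i$, every $w\in V^*$ and every class $V'$ on the other side.
\item Every node has at most $\Delta/q$ internal edges to each set $S_i\setminus V^*$. Every node outside $V^*$ lies in at most $\Delta/q$ of the sets $S_i$.
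\item For every $i$ and every nontrivial cluster $C$, we have $y(w,U_i)=1\pm g^{-2}$ for all $w\in C$. The sum of $(\Delta/d_v)\psi_v\psi_v^\top$ over either side of $U_i\cap C$ has norm at most $1-1/g+g^{-2}$.
\end{enumerate}
\end{theorem}

Property (S2) is exact, and it is necessary if $F_i$ is to be completed by internal edges. Properties (S3)--(S5) say that $S_i$ and $U_i$ resemble random sets.

\subsubsection{The relay}

We next match most of $S_i$ by soft edges. The usual greedy process is too slow. When an $\eta$ fraction of the nodes is free, a node needs about $1/\eta$ probes to find a free neighbor. Thus every halving of $\eta$ costs $\Theta(n)$ time.

Instead, we line up the $2q$ classes so that the sides alternate. Half of the first class is matched into the second class. The remaining half of the second class is matched into the third, and so on. The receiving class always has a constant fraction of free nodes, and only the first and the last class leave core nodes unmatched. The main point of the analysis is that deviations from density $1/2$ add up along the line, instead of multiplying.

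\begin{theorem}\label{th:relay}
Let $k=\Delta/2^{11}$. In $O(m)$ time, w.o.p., we can extend $F_1,\dots,F_k$ by soft edges to disjoint matchings $M_1,\dots,M_k$ with the following property. Let $Z_i$ be the set of nodes missed by $M_i$. Then every node has at most $3\Delta/q$ internal edges to each $Z_i$, and lies in at most $\Delta/q$ of the sets $Z_i$.
\end{theorem}

\subsubsection{From near-perfect to perfect matchings}

Finally, we remove a random $1/r$ fraction of the internal edges of $M_i$. In each cluster, the nodes that are now free form a balanced set, and they span an almost regular weighted expander. There are only $O(n/r)$ such nodes, so we can spend polylogarithmic time on each of them. To make edges available for this repair, we give up about half of the matchings.

\begin{theorem}\label{th:complete}
Given $M_1,\dots,M_k$, in $O(m)$ time we can find w.o.p.\ at least $k/4$ disjoint perfect matchings of $G$.
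\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:extract}]
Run the algorithms of Theorems~\ref{th:cluster}--\ref{th:complete} in order. Abort if a step cannot be carried out or exceeds its time bound, and verify the output in $O(m)$ time. An attempt succeeds with probability $1-o(1)$, and we repeat until one does.
\end{proof}

\section{General Graphs}\label{sec:gen}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Take $\lambda=\Theta(\log n)$ and $c'=c+2$. Give every node a random string of $\log_2\lambda$ bits. For $j\ge1$, let $G_j$ consist of the edges whose two strings first differ in position $j$. This graph is bipartite. Let $G_0$ consist of the edges whose two strings are equal.

Put $\pi_j=2^{-j}$ for $j\ge1$ and $\pi_0=1/\lambda$, so that $\sum_j\pi_j=1$. The degree of $v$ in $G_j$ is binomial with parameters $\deg(v)$ and $\pi_j$. By the inequalities of Chernoff and Markov, the following holds with constant probability. Each $G_j$ has maximum degree $\pi_j\Delta\pm O(\sqrt{\pi_j\Delta\log n})$, and $G_0$ has at most $2m/\lambda$ edges. We resample until this is the case.

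We color the graphs $G_j$ with disjoint palettes. For $j\ge1$ we use Theorem~\ref{th:main}. For $G_0$ we use the algorithm of~\cite{ABB}, which needs one color more than the maximum degree and takes $O((m/\lambda)\log\Delta)=O(m)$ time. Since $\sum_j\sqrt{\pi_j}=O(1)$, the total number of colors is $\Delta+O(\sqrt{\Delta\log n})$.
\end{proof}

\section{Open Problems}\label{sec:open}

Linear time remains open for $\omega(1)\le\Delta<\log^c n$, where the expander decomposition and our union bounds are too expensive. It also remains open for multigraphs with large multiplicities, and for deterministic algorithms. Finally, it would be interesting to obtain $\Delta+1$ colors in general graphs in linear time. There, balance has to be replaced by a parity condition, and clusters with only $O(\Delta)$ nodes seem to need a new idea.

\part{THE ALGORITHM FOR BIPARTITE GRAPHS: FULL DETAILS}

\section{Finding the clusters: Proof of Theorem~\ref{th:cluster}}\label{sec:cluster}

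Sample each edge independently with probability $\pi=\lambda^{-10}$. W.o.p.\ all degrees in the sample lie in $[\pi\Delta/2,2\pi\Delta]$. Apply Theorem~\ref{th:sw} to the sample with $\phi=\lambda^{-6}$, and take the parts as clusters. This needs $O(m)$ time.

\paragraph{Proof of (C1).} The sample contains $O(\pi m\lambda^{-3})\le\pi m/(4\lambda^2)$ external edges. Consider a fixed partition that cuts more than $m/(2\lambda^2)$ edges of $G$. By Chernoff's bound, it cuts at most $\pi m/(4\lambda^2)$ sampled edges with probability at most $\exp(-\pi m/(16\lambda^2))\le n^{-2n}$. There are at most $n^n$ partitions. So, with probability $1-o(1)$, the number $m'$ of external edges of $G$ is at most $m/(2\lambda^2)$.

Initially let $V^*$ contain all nodes. While some node of $V^*$ has fewer than $\Delta/4$ soft edges, remove it from $V^*$. This takes $O(m)$ time. Consider the number of pairs (node of $V^*$, incident hard edge), which starts at $2m'$. A removal destroys more than $3\Delta/4$ such pairs and creates fewer than $\Delta/4$. Hence there are at most $4m'/\Delta$ removals, and they turn at most $m'$ soft edges into hard ones. Thus $|X|\le2m'\le m/\lambda^2$.

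\paragraph{Proof of (C2).} Let $C$ be a nontrivial cluster and let $Q\subset C$. The sample alone has at least $(\phi\pi\Delta/2)\min\{|Q|,|C\setminus Q|\}$ edges between $Q$ and $C\setminus Q$. So $G[C]$ has conductance at least $\lambda^{-16}/2$. Taking $Q=\{v\}$ gives $d_v\ge\Delta/g$.

Let $A$ be the matrix with entries $a_{uv}/\sqrt{d_ud_v}$, for $u\in C\cap L$ and $v\in C\cap R$. Its largest singular value is $1$, and the corresponding singular vectors have entries $\sqrt{d_v/e_C}$. Subtract this rank-one term, and let $P\Sigma P'^\top$ be a singular value decomposition of the remainder. Cheeger's inequality gives $\|\Sigma\|\le1-\lambda^{-32}/8\le1-1/g$.

Let the vectors $\psi_u$ for $u\in L$ be the rows of $P\Sigma^{1/2}$, and let the vectors $\psi_v$ for $v\in R$ be the rows of $P'\Sigma^{1/2}$. The identity in (C2) holds, and $\sum\psi_v\psi_v^\top=\Sigma$ on either side. By Cauchy--Schwarz,
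\[
\|\psi_u\|^4=\Big(\sum_j\Sigma_{jj}P_{uj}^2\Big)^2\le\sum_j\Sigma_{jj}^2P_{uj}^2\le(AA^\top)_{uu}=\sum_v\frac{a_{uv}^2}{d_ud_v}\le g\mu\le g^{-108}.
\]
The same bound holds on the other side. \qed

\section{The splitting hierarchy: Proof of Theorem~\ref{th:split}}

\subsection{A degree-splitting procedure}

For an edge-set $F$ and a cluster $C$, let $\mathrm{net}_C(F)=\sum_{v\in C\cap L}\deg_F(v)-\sum_{v\in C\cap R}\deg_F(v)$. Internal edges contribute nothing to this quantity.

\begin{definition}
A set $F\subseteq X$ is a \emph{$D$-frame} if its maximum degree is at most $D$ and $\mathrm{net}_C(F)=D\,(|C\cap L|-|C\cap R|)$ for every cluster $C$.
\end{definition}

The set $X$ is a $\Delta$-frame, because $G$ is regular and soft edges are internal. A $1$-frame is a matching that misses a balanced subset of each cluster.

\paragraph{The subroutine SPLIT$(F)$, for a $D$-frame $F$ with $D$ even.}
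\begin{enumerate}
\item Add a new node $z_C$ for each cluster $C$. Join it by an edge, called a \emph{spoke}, to every node of $C$ that has odd degree in $F$. The degree of $z_C$ has the parity of $\mathrm{net}_C(F)$, so all degrees are now even. Partition the edges into closed trails.
\item Process the clusters one after another. To process $C$, first \emph{break} each of its internal edges $uv\in F$ independently with probability $\kappa$. This means that $uv$ is replaced, within its trail, by the spokes $uz_C$ and $z_Cv$. Then cut each trail that visits $z_C$ several times into closed trails that visit it once.
\item Orient every closed trail in one of its two directions, independently and uniformly. Let $F^+$ and $F^-$ be the sets of unbroken edges of $F$ that are directed from $L$ to $R$ and from $R$ to $L$, respectively.
\end{enumerate}

\begin{lemma}\label{lm:frame}
SPLIT$(F)$ takes $O(1+|F|\lambda)$ time, and both $F^+$ and $F^-$ are $(D/2)$-frames. W.o.p., every final trail contains at most $K$ internal edges and at most two spokes of each cluster.
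\end{lemma}
\begin{proof}
We only touch nodes that are incident to $F$. We store each trail in a balanced search tree that supports rank, split and join. Each break and each cut then costs $O(\lambda)$ time, and there are $O(|F|)$ of them.

In the auxiliary graph, each node of $G$ has degree at most $D$, and its in-degree equals its out-degree. So $F^+$ and $F^-$ have maximum degree at most $D/2$. Equally many edges enter and leave the set $C\cup\{z_C\}$, and all of them are external. This says that $\mathrm{net}_C(F^+)=\mathrm{net}_C(F^-)$. The sum of these two numbers is $\mathrm{net}_C(F)$, since only internal edges are broken. Hence both sets are $(D/2)$-frames.

When we start to process $C$, the current trails do not depend on the coins for the edges of $C$. List the internal edges of $C$ on each trail in cyclic order. The probability that some $K$ consecutive ones all stay unbroken is at most $m(1-\kappa)^K\le me^{-g}$. If this does not happen, then the last claim holds for $C$ right after $C$ is processed. Later steps only subdivide edges of other clusters and cut trails, so the claim remains true.
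\end{proof}

We apply SPLIT recursively, starting from $X$, for $\log_2\Delta\le\lambda$ levels. The leaves of the recursion are disjoint $1$-frames $F_1,\dots,F_\Delta$, which proves (S2). The frames on one level are disjoint, so the total time is $O(\Delta+|X|\lambda^2)=O(m)$.

\subsection{The leaves resemble random sets}

\begin{lemma}\label{lm:conc}
Fix a leaf $i$, a cluster $C$ and numbers $\nu\le b$.
\begin{enumerate}[label=(\alph*)]
\item Let $(Q_v)_{v\in C}$ be fixed positive semidefinite matrices of dimension at most $n$, with $\|Q_v\|\le\nu$ and $\|\sum_vQ_v\|\le b$. Then w.o.p.
\[
\Big\|\sum_{v\in C\cap U_i}Q_v-\sum_{v\in C}\frac{d_v}{\Delta}Q_v\Big\|=O\big(\lambda^2\sqrt{K\nu b}\big).
\]
\item Let $(z_v)_{v\in C}$ be fixed numbers in $[0,\nu]$ with sum at most $b$. Then w.o.p.
\[
\Big|\sum_{v\in C\cap S_i}z_v-\sum_{v\in C}p_vz_v\Big|=O\big(\lambda^2\sqrt{K\nu b}+\lambda\kappa b\big).
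\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For a $D$-frame $F$, let $f(v)$ be the number of external edges of $F$ at $v$, divided by $D$. At the root we have $1-f(v)=d_v/\Delta$. At leaf $i$, the value $1-f(v)$ is the indicator of $v\in U_i$. We bound the change of $\sum_vf(v)Q_v$ in one call to SPLIT on the path to this leaf. Condition on everything before Step 3 of the call, and assume the last claim of Lemma~\ref{lm:frame}.

Up to a sign that is fixed in advance, $f(v)$ changes by $1/D$ times the difference between the external out-degree and the external in-degree of $v$. This equals $\frac1D\sum_\tau\epsilon_\tau c_\tau(v)$, where $\tau$ ranges over the trails, the $\epsilon_\tau$ are independent uniform signs, and the $c_\tau(v)$ are fixed integers. A trail enters and leaves $v$ equally often. Hence $|c_\tau(v)|$ is at most the number of internal edges and spokes of $\tau$ at $v$. It follows that
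\begin{equation}\label{eq:c}
\sum_{v\in C}|c_\tau(v)|\le2K+2\qquad\text{and}\qquad\sum_\tau|c_\tau(v)|\le D.
\end{equation}
Let $Y_\tau=\frac1D\sum_{v\in C}c_\tau(v)Q_v$. Since squaring is operator convex, \eqref{eq:c} gives
\[
\sum_\tau Y_\tau^2\preceq\frac{2K+2}{D^2}\sum_\tau\sum_{v\in C}|c_\tau(v)|\,Q_v^2\preceq\frac{(2K+2)\nu}{D}\sum_{v\in C}Q_v.
\]
This also bounds each $\|Y_\tau\|^2$. Lemma~\ref{lm:matrix} now yields $\|\sum_\tau\epsilon_\tau Y_\tau\|=O(\lambda^2\sqrt{K\nu b/D})$. Sum over $D=2,4,\dots,\Delta$.

(b) Now let $f(v)=\deg_F(v)/D$. Then $1-f(v)$ equals $p_v$ at the root, and it is the indicator of $v\in S_i$ at the leaf. Breaking edges lowers $\sum_vf(v)z_v$ by a sum of independent terms, each at most $\nu$, with total mean at most $\kappa b$. By Lemma~\ref{lm:scalar}, this sum is at most $2\kappa b+\lambda^2\nu$. The effect of Step 3 is bounded exactly as in (a), where $|c_\tau(v)|$ is now at most the number of spokes of $\tau$ at $v$. Sum over the at most $\lambda$ levels, and use $\lambda^3\nu\le\lambda^2\sqrt{K\nu b}$.
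\end{proof}

\subsection{Verifying the remaining properties}

Each count in (S1) is a sum of independent terms of size at most $\mu\Delta$. So (S1) follows from Lemma~\ref{lm:scalar} with $\epsilon=\delta/4$. We now fix the classes, which are not used by SPLIT.

For (S3), apply Lemma~\ref{lm:conc}(b) with $z_v=x(w,v)$ for $v\in V'$, and $z_v=0$ otherwise. By (S1) we have $\sum_vp_vz_v=1\pm\delta/2$, and we may take $\nu=16q\mu$ and $b=8$. The error is $O(\lambda^2g^{-33}+\lambda g^{-29})=o(\delta)$.

For the first part of (S4), apply Lemma~\ref{lm:conc}(b) with $z_v=a_{wv}/\Delta$ for $v\notin V^*$, and $z_v=0$ otherwise. Here $\sum_vp_vz_v=0$, $\nu=\mu$ and $b=1$, so the error is $o(1/q)$. For the second part, note that all $\Delta$ edges at a node outside $V^*$ are hard, and that the unbroken ones reach distinct leaves. So the number of leaves that miss the node equals the number of its broken edges. An edge is broken only if one of its at most $\lambda$ independent coins says so. Hence this number is at most $2\lambda\kappa\Delta+\lambda^2\le\Delta/q$.

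For (S5), apply Lemma~\ref{lm:conc}(a) twice. First take the scalars $Q_v=y(w,v)$. They satisfy $\sum_v(d_v/\Delta)Q_v=1$, with $\nu=g^2\mu$ and $b=g$. Then take $Q_v=(\Delta/d_v)\psi_v\psi_v^\top$ on one side of $C$, and zero on the other. By (C2) we have $\|\sum_v(d_v/\Delta)Q_v\|\le1-1/g$, with $\nu=g^{-53}$ and $b=g$. In both cases the error is $O(\lambda^2g^{-11})\le g^{-2}$. \qed

\section{The relay: Proof of Theorem~\ref{th:relay}}

Fix the classes and the matchings $F_i$, and assume (S1)--(S5).

\subsection{The algorithm}

\paragraph{Routes and lists.} For $0\le j<q/2$, \emph{route} $j$ is the sequence of classes
\[
L_j,\ R_{3j},\ L_{j+1},\ R_{3j+1},\ \dots,\ L_{j+q-1},\ R_{3j+q-1}\qquad(\text{indices modulo }q).
\]
Two classes $L_a$ and $R_b$ are consecutive on route $j$ only if $b-a\equiv2j$ or $b-a\equiv2j-1$. So they are consecutive on at most one route. Since $3$ is invertible modulo $q$, each class is an end of at most one route.

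For each route, every core node $u$ outside the last class gets a \emph{list} of its soft edges to the next class. These lists are disjoint. By (S1), their lengths lie between $\Delta/(8q)$ and $2p_u\Delta/q$. We shuffle each list uniformly, and cut from it $K$ disjoint \emph{blocks} of $\beta=\Delta/(8qK)$ consecutive entries.

A \emph{batch} consists of a route and an index $h\in\{1,\dots,K\}$. It owns the $h$-th block of every list of that route, and it handles $\beta/128$ of the colors, one after another. In total we handle $(q/2)K\beta/128=k$ colors. Each route handles at most $\Delta/q$ of them.

\paragraph{Handling color $i$.} Let $V_1,\dots,V_{2q}$ be the classes of the route, intersected with $S_i\cap V^*$. Let $A$ contain each node of $V_1$ independently with probability $1/2$. For $\ell=2,\dots,2q$, perform the following \emph{transfer}.
\begin{enumerate}
\item Set $B\leftarrow V_\ell$. Partition $A$ into \emph{rounds} $A_1,\dots,A_T$, where each node picks its round independently and uniformly.
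\item Process the nodes $u\in A$ in the order of their rounds. The node $u$ repeatedly reads the next unread edge $uv$ of its block. If $v\in B$, it accepts this edge with probability $1/(4p_v)$. When $u$ accepts an edge $uv$, we add the edge to $M_i$, delete $v$ from $B$, and move on to the next node.
\item Set $A\leftarrow B$.
\end{enumerate}
The algorithm fails if a block runs out. No edge is read twice, so the matchings are disjoint. Apart from reading edges, each color takes $O(n+qT)=O(n)$ time. Thus the total time is $O(m)$.

Suppose that no block runs out. Then every core node missed by $M_i$ lies in one of the two end classes of the route, and these classes are on different sides. So (S1) and (S4) imply both bounds in Theorem~\ref{th:relay}. It remains to show that w.o.p.\ no block runs out.

\subsection{Analyzing one batch}

Batches do not interact, so we fix one and reveal only its own random choices. For the analysis, let a node whose block runs out continue cyclically through its whole list, and stay unmatched if the list is exhausted. At any time, the unread entries of each list are then in uniformly random order.

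We apply Lemma~\ref{lm:scalar} below to $2^{O(\lambda)}$ adapted sums, including all their prefixes. W.o.p.\ all the resulting inequalities hold together. On this event we show, by induction on time, that the invariants below hold and that no node reads past its block.

First, consider the edges in the blocks of this batch that join a node $w$ to a given class. We claim that their $x$-weight is at most $\delta/2$. If they come from a list of $w$, the weight is at most $\beta\cdot16q/\Delta=2/K$. Otherwise the weight is a sum of independent terms, one for each list, each at most $16q\mu$. Its mean is at most $8/K$ by (S1), and Lemma~\ref{lm:scalar} gives the claim. In particular, the edges read so far between $w$ and any class have weight at most $\delta/2$. Let $x^*$ denote the weight of unread edges.

\begin{claim}\label{cl:choice}
Suppose that $x(u,B)\ge1/4$ when the turn of $u$ begins. Then, given the past, $u$ is matched to a given node $v\in B$ with probability between
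\[
\frac{x^*(u,v)}{x(u,B)+\delta}\qquad\text{and}\qquad\frac{x(u,v)}{x(u,B)-\delta}.
\]
Moreover, each read within the block of $u$ is accepted with conditional probability at least $1/40$.
\end{claim}
\begin{proof}
Let $\alpha_e$ be the acceptance probability of an unread edge $e$ in the list of $u$, and let $\alpha=\sum_e\alpha_e$. Put $\gamma=4q/(\Delta p_u)\le\delta/2$. An unread edge $e$ into $B$ has weight $\gamma\alpha_e$, so $\gamma\alpha=x^*(u,B)\ge x(u,B)-\delta/2$.

Imagine tossing all acceptance coins in advance. The chosen edge is uniform among those whose coin succeeds. So $e$ is chosen with probability $\alpha_e\Ex[1/(1+N)]$, where $N$ counts the other successful coins and $\alpha-1\le\Ex N\le\alpha$. By Jensen's inequality, $\Ex[1/(1+N)]\ge1/(1+\alpha)$. On the other hand,
\[
\Ex\Big[\frac1{1+N}\Big]=\int_0^1\Ex[z^N]\,dz\le\int_0^1e^{-(1-z)\Ex N}\,dz\le\frac1{\alpha-1}.
\]
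Multiplying numerators and denominators by $\gamma$ gives the first statement.

During the turn, as long as we stay in the block, the unread edges have total acceptance probability at least $(1/4-\delta/2)/\gamma$. There are at most $2p_u\Delta/q=8/\gamma$ of them. This gives the second statement.
\end{proof}

We say that $A$ has \emph{error} $\theta$ if $x(v,A)=1/2\pm\theta$ for every core node $v$ on the other side. The initial set $A$ has error $2\delta$, by (S3) and Lemma~\ref{lm:scalar}.

\begin{claim}\label{cl:transfer}
If $A$ has error $\theta\le1/10$ before a transfer, then $x(u,B)\ge1/4$ at the beginning of every turn. The new set $A$ has error $\theta+O(1/T)$.
\end{claim}
\begin{proof}
By Lemma~\ref{lm:scalar}, we have $x(v,A_t)=(1/2\pm\theta)/T\pm\delta$ for every round $t$ and every core node $v$ on the side of $B$. Let $B_t$ be the set $B$ after round $t$. Let $f_t^-$ and $f_t^+$ be the minimum and the maximum of $x(w,B_t)$ over all core nodes $w$ on the side of $A$. By (S3), we have $f_0^-,f_0^+=1\pm\delta$. Consider round $t$, and assume inductively that $f_{t-1}^-\ge1/3$.

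Fix such a node $w$. Let $D_w$ be the decrease of $x(w,B)$ so far in this round. Let $\hat D_w$ be the sum, over the turns so far in this round, of its conditional expected decrease. One turn decreases $x(w,B)$ by at most $16q\mu$. So Lemma~\ref{lm:scalar} with $\epsilon=\delta$ gives $|D_w-\hat D_w|\le\delta(\hat D_w+1)$ at all times.

We first show that $D_w\le8/T$ for all $w$, by induction on the turns. If this holds before each of the turns so far, then each of them began with $x(u,B)\ge1/3-8/T\ge1/4$. Claim~\ref{cl:choice} then gives
\[
\hat D_w\le\sum_{v\in B_{t-1}}x(w,v)\,\frac{x(v,A_t)}{1/4-\delta}\le2\cdot\frac{0.7}{T}\cdot5=\frac7T,
\]
and hence $D_w\le8/T$.

Therefore $f_{t-1}^--8/T\le x(u,B)\le f_{t-1}^+$ throughout the round. We use Claim~\ref{cl:choice} again. For the lower bound we count only the nodes of $B_t$, which are free during the whole round. At the end of the round we obtain
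\begin{align*}
\hat D_w&\le x(w,B_{t-1})\,\frac{(1/2+\theta)/T+\delta}{f_{t-1}^--8/T-\delta},\\
\hat D_w&\ge\big(x(w,B_{t-1})-8/T\big)\,\frac{(1/2-\theta)/T-2\delta}{f_{t-1}^++\delta}.
\end{align*}
Since $\delta=T^{-2}$, it follows that
\[
x(w,B_{t-1})\Big(1-\frac{1/2+\theta}{Tf_{t-1}^-}\Big)-O(T^{-2})\le x(w,B_t)\le x(w,B_{t-1})\Big(1-\frac{1/2-\theta}{Tf_{t-1}^+}\Big)+O(T^{-2}).
\]
Both bounds increase with $x(w,B_{t-1})$. Thus
\[
f_t^-\ge f_{t-1}^--\frac{1/2+\theta}{T}-O(T^{-2})\qquad\text{and}\qquad f_t^+\le f_{t-1}^+-\frac{1/2-\theta}{T}+O(T^{-2}),
\]
where the implied constants are absolute. Summing over the rounds shows that $f_t^-\ge0.4-O(1/T)\ge1/3$, which continues the induction. It also shows that $f_T^-$ and $f_T^+$ are $1/2\pm(\theta+O(1/T))$.
\end{proof}

Each color needs fewer than $2q$ transfers, so its error stays below $2\delta+O(q/T)\le1/10$. Hence Claim~\ref{cl:choice} applies to every turn. Suppose that all $\beta$ entries of some block are read. By Claim~\ref{cl:choice} and Lemma~\ref{lm:scalar}, at least $\beta/80$ of them are accepted. But a block supplies at most one edge to each of the $\beta/128$ colors of its batch. This contradiction completes the induction on time, and the proof of Theorem~\ref{th:relay}. \qed

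\section{Completing the matchings: Proof of Theorem~\ref{th:complete}}\label{sec:complete}

Fix $M_1,\dots,M_k$. By (S2), each set $Z_i\cap C$ is balanced. In particular, $Z_i$ meets only nontrivial clusters. Note that $U_i$ consists of $Z_i$ and the endpoints of the internal edges of $M_i$.

\subsection{Freeing a random set of nodes}

Give every node $v\in R$ an independent uniform label $b(v)\in\mathbb Z_r$, and give color $i$ the label $b_i=i\bmod r$. Let $M_i^\circ$ be the set of internal edges of $M_i$ whose right endpoint has label $b_i$. Let $W_i$ be the set of nodes missed by $M_i\setminus M_i^\circ$. Then $W_i\cap C$ is balanced for every $C$. On each side, taken separately, $W_i\setminus Z_i$ contains each node of $U_i\setminus Z_i$ independently with probability $1/r$.

\begin{lemma}\label{lm:absorber}
Fix $i$ and a nontrivial cluster $C$. Let $N$ be the number of nodes on each side of $W=W_i\cap C$. Let $Y$ be the matrix with entries $r\,y(u,v)$, for $u\in W\cap L$ and $v\in W\cap R$. W.o.p.\ we have $3\le N\le2e_C/(r\Delta)$, all row and column sums of $Y$ are $1\pm O(g^{-2})$, and $\|Y-J/N\|\le1-1/g+O(g^{-2})$.
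\end{lemma}
\begin{proof}
Let $Z=Z_i\cap C$. One edge has $y$-weight at most $g^2/\Delta$. So Theorem~\ref{th:relay} gives $r\,y(w,Z)\le3rg^2/q=3g^{-5}$ for all $w\in C$. Next, $r\,y(w,W\setminus Z)$ is a sum of independent terms of size at most $rg^2\mu$. Its mean is $y(w,U_i\setminus Z_i)=1\pm O(g^{-2})$ by (S5). Lemma~\ref{lm:scalar} gives
\begin{equation}\label{eq:rows}
r\,y(w,W)=1\pm O(g^{-2})\qquad\text{for all }w\in C.
\end{equation}
This proves the claim about row and column sums. It also gives $N\ge3$, since every term of the sum is at most $rg^2\mu$.

Put $\rho=r\Delta/e_C$. For a set $Q$ on one side of $C$, we have $\rho|Q|=\sum_w(d_w/e_C)\,r\,y(w,Q)$, where $w$ ranges over the other side. The coefficients $d_w/e_C$ sum to $1$. Therefore $\rho N=1\pm O(g^{-2})$, and each side of $Z$ has at most $3g^{-5}/\rho$ nodes. This gives the upper bound on $N$, and it remains to bound $\|Y-\rho J\|$.

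Let $\xi_v=\sqrt{r\Delta/d_v}\,\psi_v$. By (C2), the entries of $Y-\rho J$ are $\langle\xi_u,\xi_v\rangle$. The sum of $\xi_v\xi_v^\top$ over one side of $W\setminus Z$ has independent positive semidefinite terms of norm at most $rg\cdot g^{-54}=g^{-47}$. By (S5), its mean has norm at most $1-1/g+g^{-2}$. By Lemma~\ref{lm:matrix}, the sum itself has norm at most $1-1/g+2g^{-2}$. This holds on both sides, so the same bound applies to the submatrix of $Y-\rho J$ indexed by $W\setminus Z$.

Now consider the rows indexed by $Z$. In this submatrix, the absolute row sums are at most $3$ and the absolute column sums are at most $6g^{-5}$. The norm of a matrix is at most the geometric mean of these two bounds, so it is $O(g^{-5/2})$ here. The columns indexed by $Z$ are handled in the same way.
\end{proof}

\subsection{Giving each color its own edges}

Partition the edges of $G$ into \emph{groups}: the matchings $M_1,\dots,M_k$, and a singleton for every other edge. \emph{Release} each group independently with probability $1/2$. W.o.p., at least $k/4$ of the matchings $M_i$ are not released.

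For $u\in L$, $v\in R$ and $b\in\mathbb Z_r$, we build the lists
\[
I(u,b)=\{i:b_i=b,\ u\in W_i\}\qquad\text{and}\qquad I(v)=\{i:b_i\ne b(v),\ v\in Z_i\}.
\]
This takes $O(nk+nr)=O(m)$ time. If $u,v\in W_i$, then $i$ lies in the disjoint union $I_{uv}=I(u,b(v))\cup I(v)$.

W.o.p.\ we have $|I_{uv}|\le2\Delta/r^2$ for all $u$ and $v$. Indeed, at most $2\Delta/q$ colors have $u\in Z_i$ or $v\in Z_i$. Every other color in $I(u,b)$ has label $b$ and matches $u$ to a node with label $b$. The number of such colors is a sum of independent terms, one for each neighbor of $u$. Each term is at most $\mu\Delta$, and the mean is at most $k/r^2$. So Lemma~\ref{lm:scalar} applies. From now on we fix the labels.

Every released internal edge $uv$ independently picks at most one color. Each color of $I_{uv}$ is picked with probability $2sr\Delta/(d_ud_v)$. These probabilities sum to at most $4sg^2/r<1$, and the pick takes constant time. If the edge picks $i$ and $u,v\in W_i$, we add it to a graph $\Gamma_i$ on the node-set $W_i$. The graphs $\Gamma_i$ are edge-disjoint and use only released edges.

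Fix $i$ and $C$, and let $H$ be the biadjacency matrix of $\Gamma_i$ on $W_i\cap C$. Then $\Ex H=sY$. Moreover, $H=\sum_jH_j$ is a sum of independent matrices, one for each group. Every group is a matching, so $\|H_j-\Ex H_j\|\le1$. The sums $\sum_j\Ex H_jH_j^\top$ and $\sum_j\Ex H_j^\top H_j$ are diagonal, and their entries are expected degrees, which are at most $2s$. Lemma~\ref{lm:matrix} gives $\|H-sY\|=O(\lambda\sqrt s)$. Likewise, each degree is a sum of independent Bernoulli variables, so it is within $O(\lambda\sqrt s)$ of its mean. Since $\lambda/\sqrt s=o(1/g)$, we conclude that w.o.p.
\begin{equation}\label{eq:H}
\text{all degrees are }(1\pm\eta)s\text{ with }\eta=o(1/g),\qquad\text{and}\qquad\|H/s-J/N\|\le1-\frac1{2g}.
\end{equation}

\subsection{Finding the perfect matchings}

\begin{lemma}\label{lm:hk}
If \eqref{eq:H} holds, then the graph of $H$ has a perfect matching, and the Hopcroft--Karp algorithm finds one in $O(Nsg\lambda)$ time.
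\end{lemma}
\begin{proof}
Let $Q$ be a nonempty set of $\alpha N$ left nodes with $\alpha\le2/3$, and let $Q'$ be its neighborhood. Write $\one_Q=\alpha\one+f$. Then $f\perp\one$ and $\|f\|^2=(1-\alpha)|Q|$. By \eqref{eq:H}, we have $\|H^\top f/s\|^2\le(1-1/(2g))\|f\|^2$. The vectors $H\one/s$ and $H^\top\one/s$ are within $\eta\sqrt N$ of $\one$, which implies $|\langle H^\top\one/s,H^\top f/s\rangle|\le2\eta\sqrt N\|f\|$. Expanding the square, we get
\[
\|H^\top\one_Q/s\|^2\le\Big(1-\frac{1-\alpha}{2g}+O(\eta)\Big)|Q|.
\]
The vector $H^\top\one_Q/s$ is supported on $Q'$ and its entries sum to at least $(1-\eta)|Q|$. So its squared norm is at least $(1-\eta)^2|Q|^2/|Q'|$. Hence $|Q'|\ge(1+1/(7g))|Q|$. The same holds for sets of right nodes.

Consider a matching that is not perfect, with a free left node $u$ and a free right node $v$. Search from $u$ along alternating paths. Unless an augmenting path is found, the number of left nodes reached grows by a factor $1+1/(7g)$ in every two steps, until it exceeds $2N/3$. This takes $O(g\lambda)$ steps. The same is true of the search from $v$. Each search then contains more than $2N/3-1$ matched edges, out of at most $N-1$. As $N\ge3$, they share a matched edge. This gives an alternating walk from $u$ to $v$, which contains an augmenting path of length $O(g\lambda)$. So the algorithm reaches a perfect matching within $O(g\lambda)$ phases, each of which takes $O(Ns)$ time.
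\end{proof}

For each matching $M_i$ that is not released, we output $M_i\setminus M_i^\circ$ together with a perfect matching of $\Gamma_i$. These are disjoint perfect matchings of $G$. For one color, the values of $N$ sum to at most $2m/(r\Delta)=n/r$ over all clusters. So all calls to Hopcroft--Karp together take $O(k\cdot(n/r)\cdot sg\lambda)=O(m)$ time. \qed

\section{Putting the pieces together: Proof of Theorem~\ref{th:main}}\label{sec:reduction}

Let $G$ be a simple bipartite graph, and let $\lambda$ be the least power of two with $\lambda\ge\log_2(8m)$. We may assume that $n$ is large. For a suitable constant $c$, the condition $\Delta\ge\log^cn$ implies $\Delta\ge(4\lambda^3/\mu)^{10}$.

\subsection{Making the graph regular}

We merge nodes of the same side into \emph{bins} of total degree at most $\Delta$, and add dummy edges to make the result $\Delta$-regular. A proper coloring of this multigraph induces one of $G$. Let $N=\lceil2m/\Delta\rceil+1$. If we fill one bin at a time, then any two consecutive bins have total degree more than $\Delta$. So $N$ bins suffice for each side.

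\medskip\noindent\emph{Case 1. $N\le\Delta^{1/5}$.} Pack the nodes in this way and add dummy edges arbitrarily. Repeatedly find a perfect matching in the underlying simple graph, and remove as many parallel copies of it as possible. Each iteration takes $O(N^3)$ time plus the size of its output, and it makes some pair of bins non-adjacent. The total time is $O(N^5+N\Delta)=O(m)$, and we are done.

\medskip\noindent\emph{Case 2. $N>\Delta^{1/5}$.} We use $2N$ bins on each side. Pack the nodes of degree at least $\Delta^{0.9}$ into the first $N$ bins as above. Place every other node in one of the last $N$ bins, independently and uniformly. By Lemma~\ref{lm:scalar}, w.o.p.\ each of these bins has total degree at most $3\Delta/4+2\lambda^2\Delta^{0.9}\le\Delta$. Now give each bin one slot for every edge that it lacks. Each side has $2N\Delta-m\ge N\Delta$ slots, and we join the slots of the two sides by a uniformly random bijection. The result is $\Delta$-regular and has $2N\Delta\le8m$ edges.

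We next bound its multiplicities. Each of the first $N$ bins has at most $\Delta^{0.1}$ nodes. Since $G$ is simple, two such bins share at most $\Delta^{0.2}$ original edges. Now take one of the last $N$ bins, and condition on the placement of the other side. The number of its original edges to a given bin is a sum of independent terms of size at most $\Delta^{0.9}$, with mean at most $\Delta/N$. Finally, reveal the partners of the slots of one bin one at a time. Each partner lies in a given bin with conditional probability at most $1/(N-1)$. By Lemma~\ref{lm:scalar}, w.o.p.\ all multiplicities are at most
\[
2\lambda^2\Delta^{0.9}\le\mu\cdot\frac{\Delta}{2\lambda}.
\]
We check the degrees and the multiplicities in $O(m)$ time, and resample if necessary.

\subsection{Extracting the color classes}

\begin{lemma}\label{lm:factor}
Given a $D$-regular bipartite multigraph and an integer $0\le D'\le D$, we can find a $D'$-regular spanning subgraph in linear time.
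\end{lemma}
\begin{proof}
Assume that $0<D'<D$. If $D$ is odd, find a perfect matching by Theorem~\ref{th:cos}, move it to the output, and decrease both $D$ and $D'$ by one. Then split the graph into two $(D/2)$-regular halves along Euler tours. If $D'\ge D/2$, output the first half and decrease $D'$ by $D/2$. In either case, recurse on the second half. The running times form a geometric series.
\end{proof}

Let $D$ be the degree of the uncolored part of the multigraph, so that initially $D=\Delta$. While $D\ge\Delta/\lambda$, we do the following. Let $D'$ be the largest power of two that is at most $D$, and find a $D'$-regular spanning subgraph by Lemma~\ref{lm:factor}. Since $D'\ge\Delta/(2\lambda)$, its multiplicities are at most $\mu D'$. So Theorem~\ref{th:extract} finds $D'/2^{13}\ge D/2^{14}$ disjoint perfect matchings in it. We give each of them a new color and delete it.

An iteration takes $O(ND)$ expected time and shrinks $D$ by a constant factor. Hence all iterations together take $O(N\Delta)=O(m)$ expected time. The remaining graph is $D$-regular and has $O(m/\lambda)$ edges. Theorem~\ref{th:cos} colors it with $D$ further colors in $O((m/\lambda)\log\Delta)=O(m)$ time. In total we use exactly $\Delta$ colors. \qed

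\end{document}
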